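\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\Per}{Per}

\title[Rational maps with few additions]{Rational maps with few additions: from expanding cross-ratios to uniform boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37P35; Secondary: 37P15, 37P30, 11G50, 11J97.}
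\keywords{preperiodic points, uniform boundedness, additive complexity, Vojta's conjecture, semigroup dynamics.}

\begin{document}

\begin{abstract}
Let $K$ be a function field of characteristic zero whose constant field is finitely generated. We prove that the number of $K$-rational preperiodic points of a non-isotrivial rational map is bounded in terms of $K$ and the number of additions needed to write the map down. The degree of the map plays no role. The number of periodic points stays bounded even when arbitrarily many such maps are composed. We also prove the dynamical Lang conjecture for these maps, with a constant that is polynomial in the degree. Assuming Vojta's conjecture, the same statements hold over number fields, with constants that depend on the field only through its degree. All of these results come from one theorem: a short composition of such maps must increase the heights of the cross-ratios of any large set of rational points.
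\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preperiodic points and additive complexity}
For a rational map $f\in K(x)$ of degree at least two, write $\PrePer(f,K)$ and $\Per(f,K)$ for its sets of preperiodic and periodic points in $\PP^1(K)$. Over a number field these sets are finite, and Morton and Silverman \cite{MS} predicted that very little information about $f$ is needed to bound them.

\begin{conjecture}[Morton--Silverman]\label{conj:MS}
If $K$ is a number field and $f\in K(x)$ has degree $d\ge2$, then $|\PrePer(f,K)|$ is bounded in terms of $d$ and $[K:\Q]$.
\end{conjecture}

There is a parallel conjecture for non-isotrivial maps over function fields. The following results are the closest to ours.
\begin{itemize}
\item Over function fields, Doyle and Poonen \cite{DP} proved uniform boundedness for $x^d+c$, and Ji and Xie \cite{JX} proved it along any fixed curve in the moduli space of complex rational maps. Looper and Yap \cite{LY} proved the analogue for abelian varieties.
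\item Looper \cite{L1,L2} proved it for polynomials of a fixed degree over a fixed field, assuming the $abcd$ conjecture, which is a case of Vojta's conjecture. Zhang \cite{Z} proved it unconditionally for $x^d+c$, with $d\ge4$ and the number field fixed.
\item Doyle and Hindes \cite{DH} found that for $x^d+c$ the bound can be taken \emph{independent of $d$}. Over number fields they assume the $abc$ conjecture, and $abcd$ for $d\le4$. The case $K=\Q$ is due to Panraksa \cite{Pa}.
\end{itemize}

The last result suggests that the degree is not the right parameter in Conjecture~\ref{conj:MS}. Some parameter is needed, since interpolation produces polynomials with any prescribed cycle. We show that it is enough to count additions.

\begin{defin}\label{def:cx}
A function $f\in K(x)^\times$ has \textbf{(additive) complexity} at most $\sigma$ if there are $u_0=x,u_1,\dots,u_\sigma\in K(x)^\times$ with the following property. Writing $\Gamma_i$ for the multiplicative group generated by $K^\times$ and $u_0,\dots,u_i$, each $u_i$ with $i\ge1$ is a sum of two elements of $\Gamma_{i-1}$, and $f\in\Gamma_\sigma$.
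\end{defin}

Thus constants, products, quotients and powers cost nothing. The map $x^d+c$ has complexity $1$, and a polynomial with $m$ terms has complexity at most $m-1$. The map $(x^i+a)^j/(x^l+b)^m+cx^n$ has complexity at most $3$, whatever the exponents and coefficients. Every map of degree $d$ has complexity at most $2d$.

\begin{defin}\label{def:field}
We say that $K$ is \textbf{admissible} in either of the following cases:
\begin{enumerate}
\item[(F)] $K$ is the function field of a smooth, projective, geometrically connected curve over a finitely generated field $k$ of characteristic zero;
\item[(N)] $K$ is a number field, and Vojta's conjecture (Conjecture~\ref{conj:vojta}) is true.
\end{enumerate}
In case (F), a map is \textbf{isotrivial} if it is conjugate over $\overline K$ to an element of $\overline k(x)$. In case (N), no map is called isotrivial. In the theorems below, a constant that depends on $K$ depends only on $[K:\Q]$ in case (N).
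\end{defin}

\begin{thm}\label{thm:main}
Let $K$ be admissible and let $\sigma\ge1$. There is a constant $B=B(K,\sigma)$ such that
\[
|\PrePer(f,K)|\le B
\]
for every non-isotrivial $f\in K(x)$ of degree at least two and complexity at most $\sigma$.
\end{thm}

In particular, Vojta's conjecture implies Conjecture~\ref{conj:MS} with the degree replaced by the complexity. We obtain Theorem~\ref{thm:main} from a statement about the canonical height $\hat h_f$. Let $h(f)$ be the height of the coefficient vector of $f$ in lowest terms, and put
\[
h_*(f):=\max\Big\{1,\ \inf_{\gamma\in\mathrm{PGL}_2(K)}h(\gamma\circ f\circ\gamma^{-1})\Big\}.
\]

\begin{thm}\label{thm:lang}
Let $K$ be admissible and let $\sigma\ge1$. There is an integer $B=B(K,\sigma)$ such that the following hold for every non-isotrivial $f\in K(x)$ of degree $d\ge2$ and complexity at most $\sigma$.
\begin{enumerate}
\item[\textup{(1)}] At most $B$ points $p\in\PP^1(K)$ satisfy $\hat h_f(p)\le d^{-B}h_*(f)$.
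\item[\textup{(2)}] Every non-preperiodic $p\in\PP^1(K)$ satisfies $\hat h_f(p)\ge d^{-2B}h_*(f)$.
\end{enumerate}
\end{thm}

For fixed $d$, part (2) gives Silverman's dynamical Lang conjecture \cite[Conjecture 4.98]{Si}.

\subsection{Periodic points in semigroups}
Doyle and Hindes also study semigroups generated by unicritical polynomials. The complexity of a word in such a semigroup can grow with its length, so Theorem~\ref{thm:main} gives no uniform bound there. For periodic points a uniform bound exists nonetheless.

\begin{thm}\label{thm:semigroup}
Let $K$ be admissible and let $\sigma\ge1$. There is a constant $B=B(K,\sigma)$ with the following property. Let $f=f_\ell\circ\dots\circ f_1$, where $\ell$ is arbitrary and each $f_i\in K(x)$ has complexity at most $\sigma$. If $f$ is non-isotrivial and has degree at least two, then $|\Per(f,K)|\le B$.
\end{thm}

For instance, one constant bounds the periods of the rational periodic points of all non-isotrivial compositions of quadratic maps over $K$, although these compositions form families of unbounded dimension. Canci and Vishkautsan \cite{CV} proved such a bound for finitely generated semigroups over number fields, in terms of the number of primes of bad reduction. Here the bad primes are unrestricted.

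\begin{remark}\label{rem:anyk}
In case (F) all of our theorems are unconditional. If ``complexity at most $\sigma$'' is replaced by ``degree at most $\sigma$'', they hold for \emph{every} constant field of characteristic zero, with constants depending only on $\sigma$ and the genus $g_K$. See Remark~\ref{rem:proofanyk}.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} needs some hypothesis on $k$: over $\C(t)$, the point $\zeta t$ is preperiodic for $x^d+t-t^d$ whenever $\zeta^d=1$. Also, Theorem~\ref{thm:semigroup} fails for preperiodic points. Indeed, $(x-a)(x-b)$ identifies $a$ with $b$, so a composition of quadratic polynomials can send any finite subset of $K$ to one of its own elements.
\end{remark}

\begin{remark}
Over number fields our results are conditional, and our hypothesis is stronger than the $abc$ conjecture used in \cite{DH}. Unlike \cite{DH}, we do not classify portraits or treat positive characteristic.
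\end{remark}

The three theorems follow from a statement in which no periodicity appears. For a finite set $X\subset\PP^1(K)$, let $\Delta(X)$ be the largest height of a cross-ratio of four distinct points of $X$, with $\Delta(X)=0$ if $|X|<4$.

\begin{thm}\label{thm:expand}
Let $K$ be admissible and let $\sigma,A\ge1$. There are integers $s$ and $B$, depending on $K$, $\sigma$ and $A$, with the following property. Let $f_1,\dots,f_s\in K(x)$ have degree at least two and complexity at most $\sigma$. Let $X_0\subset\PP^1(K)$ be a finite set with $|X_0|\ge B$, and put $X_i=f_i(X_{i-1})$. Then
\[
\max_{1\le i\le s}\Delta(X_i)\ge A\,\Delta(X_0).
\]
\end{thm}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects facts about heights and bounds the solutions of linear equations in multiplicative groups. Section~\ref{sec:config} studies how the points of a large set approach one another at the places of $K$, and shows that a map of bounded degree can decrease $\Delta$ by at most a bounded factor. Section~\ref{sec:large} treats maps of bounded complexity and arbitrary degree. The theorems above are proved in Section~\ref{sec:dyn}.

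\section{Vojta's conjecture and linear equations}\label{sec:prelim}

\subsection{Heights and cross-ratios}
Sums $\sum_v$ run over the places of $K$ (trivial on $k$ in case (F)) and carry the usual weights. Thus the product formula holds, and $h(\alpha)=\sum_v\log^+|\alpha|_v$ is the absolute logarithmic height in case (N) and the degree of $\alpha$ in case (F). We write $\|\cdot\|_v$ for the maximum norm. Put
\[
\iota=1\ \text{ in case (N)},\qquad \iota=0\ \text{ in case (F)}.
\]
Implied constants may depend on $K$, in the sense of Definition~\ref{def:field}, and on the parameters indicated. A finite set is \emph{large} if its cardinality exceeds a constant of the same kind.

We write the cross-ratio as
\[
[p,q;r,r']=\frac{(p-q)(r-r')}{(p-r)(q-r')}.
\]
A coordinate on $\PP^1$ is \emph{$X$-normalized} if it takes the values $0,1,\infty$ at three points of $X$. In such a coordinate, $h(p)\le\Delta(X)$ for all $p\in X$. In any coordinate,
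\begin{equation}\label{eq:cr}
\Delta(X)\le4\max_{p\in X}h(p)+\iota\log4 .
\end{equation}
In case (N), Northcott's theorem shows that $\Delta(X)\to\infty$ as $|X|\to\infty$, uniformly for fields of bounded degree. So in both cases, \emph{an error $O(\iota)$ is at most $\epsilon\Delta(X)$ once $X$ is large in terms of $\epsilon$}. We use this often.

If $f\in K(x)$ has degree $d\ge1$, the usual resultant argument gives
\begin{equation}\label{eq:ht}
|h(f(p))-d\,h(p)|\le2d\,\big(h(f)+\iota\log2d\big).
\end{equation}
The values of $f$ on a set $J$ of at least $2d+1$ points impose linear conditions that determine its coefficients up to a scalar. Cramer's rule therefore gives
\begin{equation}\label{eq:interp}
h(f)\ll_d\max_{p\in J}\big(h(p)+h(f(p))\big)+\iota .
\end{equation}
In particular, two $X$-normalized coordinates differ by a M\"obius map of height $\ll\Delta(X)+\iota$.

Finally, in case (N), if a subfield $L\subseteq K$ is generated by any number of elements of height at most $M$, then
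\begin{equation}\label{eq:disc}
\log|\mathrm{disc}(L)|\ll M+1 .
\end{equation}
Indeed, at most $[K:\Q]$ of these elements suffice to generate $L$, so $L$ has a primitive element of height $\ll M+1$.

\subsection{Functions of bounded complexity}
If $f$ and $g$ have complexities $\sigma$ and $\tau$, then $fg$ and $f\circ g$ have complexity at most $\sigma+\tau$, and $f+g$ has complexity at most $\sigma+\tau+1$. M\"obius maps have complexity at most $2$.

\begin{lem}\label{lem:rojas}
A nonconstant $f\in K(x)$ of complexity at most $\sigma$ takes each value at $O_\sigma(1)$ points of $\PP^1(K)$.
\end{lem}

\begin{proof}
Rojas \cite{Ro} bounds the number of roots of a nonzero polynomial in a finite extension $L/\Q_2$ in terms of $[L:\Q_2]$ and its additive complexity, defined without divisions. Clearing denominators at each step of Definition~\ref{def:cx} writes $f$ as a quotient of two polynomials of complexity at most $\sigma$ in that sense. A finitely generated field of characteristic zero embeds in some such $L$, and for a number field we may take $[L:\Q_2]\le[K:\Q]$.
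\end{proof}

\subsection{Linear equations in multiplicative groups}
Our hypothesis in case (N) is \cite[Conjecture 2.3]{Vo}.

\begin{conjecture}[Vojta]\label{conj:vojta}
Let $V$ be a smooth projective variety over a number field $F$, let $E$ be a normal crossings divisor on $V$, let $\mathcal A$ be a big divisor, and let $D\ge1$ and $\epsilon>0$. There is a proper closed subset $Z\subset V$ such that
\[
h_{K_V+E}(P)\le N^{(1)}(E,P)+d_F(P)+\epsilon h_{\mathcal A}(P)+O(1)
\]
for all $P\in V(\overline F)\setminus Z$ with $[F(P):F]\le D$.
\end{conjecture}

Here $N^{(1)}$ is the truncated counting function, and $d_F(P)$ is the normalized logarithmic discriminant of $F(P)/F$. The following consequence replaces the Fermat--Catalan estimate of \cite{DH}.

\begin{prop}\label{prop:nterm}
Let $G\subset K^\times$ be generated by $m$ elements of height at most $M$. Suppose that $\alpha_1,\dots,\alpha_n\in G$ have sum zero and that no proper nonempty subsum vanishes. Then
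\[
h(\alpha_1:\dots:\alpha_n)\ll_{m,n}M+1.
\]
\end{prop}

\begin{proof}
In case (F), the $\alpha_i$ are units outside a set $S$ of at most $2mM$ geometric points. The theorem of Brownawell and Masser \cite{BM} bounds the height by $O_n(|S|+g_K)$.

In case (N) we use Noetherian induction, as in \cite[\S2]{Vo}. Let $W$ be an irreducible closed subvariety, over $\overline\Q$, of the standard torus in $\PP^{n-1}$. Suppose that the sum of the coordinates vanishes on $W$, but no proper subsum vanishes identically. It suffices to prove the bound outside a proper closed subset of each such $W$, and we may assume $\dim W>0$.

If a nontrivial one-parameter subgroup $(t^{a_i})$ stabilized $W$, then $\sum t^{a_i}x_i$ would vanish on $W$ for all $t$, and so would a proper subsum. Hence $W$ has finite stabilizer. By a theorem of Iitaka \cite{Ii}, such a subvariety of a torus is of log general type. Choose a resolution $V$ of the closure of $W$ on which the reduced preimage $E$ of the coordinate hyperplanes has normal crossings. Then $K_V+E$ is big, so $h\ll h_{K_V+E}+O(1)$ outside a proper closed subset. Conjecture~\ref{conj:vojta} now gives
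\[
h(P)\ll N^{(1)}(E,P)+d_F(P)+1
\]
on a dense open set. Let $P=(\alpha_1:\dots:\alpha_n)$. Apart from a fixed finite set of primes, $P$ meets $E$ only where some generator of $G$ is not a unit, so $N^{(1)}(E,P)\ll M+1$. Also $d_F(P)\ll M+1$ by \eqref{eq:disc}.
\end{proof}

\section{Large sets of rational points}\label{sec:config}

We first outline this section. We attach to $X$ a number $\beta_n$, which measures how often two points of a random $n$-element subset are closer to each other than to the remaining points. An inequality on $\Mbar_{0,n}$ shows that $\beta_n$ cannot decay as fast as $(\log n)/n$. A determinant shows that it does decay this fast if the images of $X$ under a chain of maps all have small height.

The idea of setting the clustering of points against a Vojta-type inequality comes from Looper \cite{L1,L2}. The use of the Miyaoka--Yau inequality for arrangements of curves goes back to Hirzebruch \cite{Hi}, and determinants built from iterates appear in Baker's work \cite{Ba}. In this section the constant field may be any field of characteristic zero, and in case (F) the constants depend on $K$ only through $g_K$.

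\subsection{A lower bound for close pairs}
For a finite set $J\subset\PP^1(K)$ with $|J|\ge4$ and distinct $p,q\in J$, put
\[
b_v(p,q;J):=\min_{r,r'}\ \log^+\big|[p,q;r,r']\big|_v^{-1},\qquad b(p,q;J):=\sum_vb_v(p,q;J),
\]
where $(r,r')$ runs over ordered pairs of distinct points of $J\setminus\{p,q\}$. This is symmetric in $p$ and $q$. For $4\le n\le|X|$, let $\beta_n=\beta_n(X)$ be the average of $b(p,q;J)$ over all $n$-element sets $J\subseteq X$ and all pairs in $J$. Then
\[
\Delta(X)\ge\beta_4\ge\beta_5\ge\dots\ge0.
\]

An $n$-tuple of distinct points defines a point of the moduli space $\Mbar_{0,n}$ of stable pointed rational curves. Let $D_{ij}$ be the boundary divisor where only the $i$th and $j$th points come together. \emph{The function $b_v(p_1,p_2;\{p_1,\dots,p_n\})$ is a local height for $D_{12}$.} To see this, note that the zero divisor of $[p_1,p_2;p_i,p_j]$ is the sum of the boundary divisors separating $\{1,2\}$ from $\{i,j\}$. Given a stable curve, consider the proper subsets of $\{3,\dots,n\}$ that are cut off by a node. Any two are nested or disjoint, so some pair $\{i,j\}$ lies in none of them. Near this curve, the corresponding zero divisor equals $D_{12}$. Hence $D_{12}$ is the scheme-theoretic intersection of these zero divisors, as required.

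For $n=4$ this says that $b(p,q;\{p,q,r,r'\})=h([p,q;r,r'])+O(\iota)$. Averaging over subsets gives the following.

\begin{lem}\label{lem:typical}
Let $m\ge4$ and $c>0$, and let $X$ be large in terms of $m$ and $c$. If $\Delta(J)\ge c\Delta(X)$ for every $m$-element set $J\subseteq X$, then $\beta_4\gg_{m,c}\Delta(X)$.
\end{lem}

Let $\Psi_i$ be the cotangent classes and $D$ the total boundary of $\Mbar_{0,n}$, and let $\pi$ forget the last point. We use the standard relations \cite{ACG}
\begin{equation}\label{eq:classes}
\Psi_i=\pi^*\Psi_i+D_{in}\quad(i<n),\qquad D=\pi^*D+\sum_{i<n}D_{in},\qquad K_{\Mbar_{0,n}}=\sum_i\Psi_i-2D.
\end{equation}
Define
\[
\psi_n:=\sum_{j=4}^n\beta_j,\qquad\delta_n:=\sum_{j=4}^n(j-1)\beta_j,\qquad\kappa_n:=n\psi_n-\delta_n=\sum_{j=4}^n\psi_j .
\]
By \eqref{eq:classes}, these are the average heights of an $n$-tuple from $X$ relative to $\Psi_i$, $D$ and $\sum\Psi_i-D$, up to errors $O_n(\iota)$.

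\begin{prop}\label{prop:BMY}
There is a constant $C_0$, independent of $n$, such that
\[
\kappa_n\le3\delta_n+C_0\Delta(X)
\]
whenever $n\ge4$ and $X$ is large in terms of $n$.
\end{prop}

\begin{proof}
Write $\Delta=\Delta(X)$.

\smallskip\noindent\textbf{Case (N).} Apply Conjecture~\ref{conj:vojta} to $\Mbar_{0,n}$ with $E=0$. Take for $\mathcal A$ the sum of the pullbacks of a point under the cross-ratio maps. It is ample, and every tuple from $X$ has $h_{\mathcal A}\ll_n\Delta+1$. The corresponding moduli point $P$ is defined over the field generated by the cross-ratios. So $d_\Q(P)\ll\Delta+1$ by \eqref{eq:disc}, with a constant independent of $n$. For $\epsilon$ small in terms of $n$, the height of $P$ relative to the canonical class is therefore at most $O(\Delta)+O_n(1)$, unless $P\in Z$.

The tuples with $P\in Z$ lie on a fixed hypersurface in $(\PP^1)^n$. They form a proportion $O_n(1/|X|)$ of all tuples, and each has height $O_n(\Delta+1)$. Averaging gives $\kappa_n-\delta_n\le C_0\Delta$ for large $X$.

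\smallskip\noindent\textbf{Case (F).} We may assume that $k$ is algebraically closed and that $\Delta\ge1$, since all terms vanish if $\Delta=0$. An $n$-tuple gives a family of stable pointed curves over the base curve. Let $\mathcal S$ be the minimal resolution of its total space, with disjoint sections $Z_1,\dots,Z_n$ and relative canonical class $\omega$. The number $\delta$ of nodes in the fibers is the height of the tuple relative to $D$. We have $\omega^2=-\delta$, and $\omega\cdot Z_i=-Z_i^2$ is the height relative to $\Psi_i$. So the nef class $\omega+\sum Z_i$ has self-intersection $\kappa$, the height relative to $\sum\Psi_i-D$.

Let $E$ be the sum of the $Z_i$ and three smooth fibers, and put $e=(n-2)(2g_K+1)$. Then $K_{\mathcal S}+E$ is nef and big, and
\[
(K_{\mathcal S}+E)^2=\kappa+2e,\qquad\chi_{\rm top}(\mathcal S\setminus E)=\delta+e.
\]
For such a pair, the logarithmic Miyaoka--Yau inequality \cite{Sa,Mi} states that $(K_{\mathcal S}+E)^2\le3\chi_{\rm top}(\mathcal S\setminus E)$. Hence $\kappa\le3\delta+e$. This proves the proposition with $C_0=1$ if $\Delta\ge e$.

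Suppose now that $\Delta<e$. Let $4\le j\le n$, fix $j-1$ points of $X$, and let $\mathcal S$ be their surface. A further point of $X$ gives a section $Z$ of $\mathcal S$. Since $\Mbar_{0,j}$ is the universal curve over $\Mbar_{0,j-1}$, the resulting $j$-tuple has height $Z_i\cdot Z$ relative to $D_{ij}$, and height
\[
\Big(\omega+\sum_{i<j}Z_i\Big)\cdot Z=-Z^2+\sum_{i<j}Z_i\cdot Z
\]
relative to $\Psi_j$. The numerical class of $Z$ is determined by $Z_1\cdot Z$ and by the components of singular fibers that $Z$ meets. As $\Delta<e$, there are $O_n(1)$ possibilities. Two distinct sections in one class have nonnegative self-intersection. So $Z^2\ge0$ for all but $O_n(1)$ points of $X$, and the remaining points give heights $O_n(1)$. Averaging yields $\psi_j\le(j-1)\beta_j+O_n(1/|X|)$. Summing over $j$ gives $\kappa_n\le\delta_n+1$ for large $X$.
\end{proof}

\begin{cor}\label{cor:growth}
For every $A\ge1$ there is an $n_0$ with the following property. If $X$ is large in terms of $A$ and $\Delta=\Delta(X)>0$, then the inequalities
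\[
\beta_4\ge\frac\Delta A,\qquad\beta_n\le A\Delta\,\frac{\log n}n\quad(4\le n\le n_0)
\]
cannot all hold.
\end{cor}

\begin{proof}
Suppose that they hold, and put $\kappa_n'=\kappa_n-C_0\Delta/4$. Since $\delta_n=n(\kappa_n-\kappa_{n-1})-\kappa_n$, Proposition~\ref{prop:BMY} says that
\[
(3n-4)\kappa_n'\ge3n\,\kappa'_{n-1}\qquad(5\le n\le n_0).
\]
We also have $\kappa_n\ge(n-3)\beta_4$, so $\kappa'_{n_1}\ge\Delta$ for some $n_1$ depending only on $A$ and $C_0$. It follows that $\kappa_n\gg_An^{4/3}\Delta$ for $n_1\le n\le n_0$. On the other hand, $\kappa_n\le n\psi_n\le A\Delta\,n(\log n)^2$. These bounds are incompatible for large $n_0$.
\end{proof}

\subsection{An upper bound for close pairs}

\begin{lem}\label{lem:det}
Let $s\ge0$, and let $g_1,\dots,g_s\in K(x)$ have degrees $d_1,\dots,d_s\ge1$. Let $d_{s+1}$ be a positive integer such that $n:=d_1\cdots d_{s+1}\ge2$. For $p\in X$ put $p_0=p$ and $p_i=g_i(p_{i-1})$. Suppose that
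\[
h(g_i)\le M\quad(1\le i\le s),\qquad d_{i+1}h(p_i)\le M\quad(0\le i\le s,\ p\in X).
\]
Then $\beta_m\le12(s+1)M/n+O_{n,s}(\iota)$ for $n+2\le m\le|X|$.
\end{lem}

\begin{proof}
Let $I\subset X$ have $n$ elements, let $r,r'$ be two further points of $X$, and put $J=I\cup\{r,r'\}$. By averaging and the monotonicity of $\beta_m$, it suffices to prove that
\begin{equation}\label{eq:pairs}
\sum_{\{p,q\}\subseteq I}b(p,q;J)\le3n(s+1)M+O_{n,s}(\iota).
\end{equation}
In the local estimates below, $O(1)$ depends on $n$ and $s$ and vanishes at nonarchimedean places.

Choose homogeneous coordinates for the points, and put
\[
\lambda_v(p,q)=-\log\frac{|p\wedge q|_v}{\|p\|_v\|q\|_v}.
\]
Then $\lambda_v\ge-O(1)$, and $\sum_v\lambda_v(p,q)=h(p)+h(q)$ for $p\ne q$. Call $\{p,q\}\subseteq I$ a \emph{$v$-pair} if $b_v(p,q;J)>0$. Distinct $v$-pairs are disjoint, because $[p,q;q',r]\cdot[p,q';q,r]=1$. For a $v$-pair,
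\begin{equation}\label{eq:d1}
b_v(p,q;J)\le-\log\big|[p,q;r,r']\big|_v\le\lambda_v(p,q)+\lambda_v(r,r')+O(1).
\end{equation}

Let $G_i$ be a homogeneous lift of $g_i$, and take $G_i(p_{i-1})$ as the coordinates of $p_i$. Put
\[
\rho_v(p)=\sum_{i=1}^s\log\frac{\|G_i\|_v\,\|p_{i-1}\|_v^{d_i}}{\|p_i\|_v}.
\]
Each summand is at least $-O(1)$, and $\sum_v\rho_v(p)\le2sM$. The quotient $(G_i(y)\wedge G_i(z))/(y\wedge z)$ is a form of bidegree $(d_i-1,d_i-1)$, whose coefficients are integral quadratic forms in those of $G_i$. Hence
\begin{equation}\label{eq:d2}
\min_{0\le i\le s}\lambda_v(p_i,q_i)\ge\lambda_v(p,q)-\rho_v(p)-\rho_v(q)-O(1).
\end{equation}

Let $R(p)\in K^n$ be the vector of all monomials that have degree $d_{i+1}-1$ in the coordinates of $p_i$ for each $0\le i\le s$. Its height is at most $(s+1)M$. Its entries are the values at $p$ of $n$ binary forms of degree $n-1$. We claim that these forms are linearly independent. Up to a common factor they are the products $\prod z_i^{a_i}$ with $0\le a_i<d_{i+1}$, where $z_0=x$ and $z_i=g_i(z_{i-1})$. The claim follows because $1,z_i,\dots,z_i^{d_{i+1}-1}$ is a basis of $K(z_i)$ over $K(z_{i+1})$ for $i<s$.

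So the determinant $\Theta$ with rows $R(p)$, $p\in I$, is nonzero. By the product formula, the numbers
\[
\Lambda_v=-\log\frac{|\Theta|_v}{\prod_{p\in I}\|R(p)\|_v}
\]
satisfy $\sum_v\Lambda_v\le n(s+1)M$. As a polynomial in the coordinates of the $p_i$ and $q_i$, each $2\times2$ minor of the rows $R(p),R(q)$ lies in the ideal generated over $\Z$ by the $p_i\wedge q_i$. Laplace expansion along the disjoint $v$-pairs therefore gives
\[
\Lambda_v\ge\sum_{v\text{-pairs }\{p,q\}}\ \min_i\lambda_v(p_i,q_i)-O(1).
\]
Combining this with \eqref{eq:d1} and \eqref{eq:d2}, we get
\[
\sum_{\{p,q\}\subseteq I}b_v(p,q;J)\le\Lambda_v+\sum_{p\in I}\rho_v(p)+\frac n2\lambda_v(r,r')+O(1).
\]
Summing over $v$ proves \eqref{eq:pairs}.
\end{proof}

\subsection{Maps of bounded degree}

\begin{prop}\label{prop:NC}
If $w\in K(x)$ has degree $d\ge1$ and $X$ is large in terms of $d$, then $\Delta(X)\ll_d\Delta(w(X))$.
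\end{prop}

\begin{proof}
Suppose that $\Delta=\Delta(X)>0$ and $\Delta(w(X))\le\epsilon\Delta$. We will choose $\epsilon$ small in terms of $d$, and then take $X$ large. Fix a $w(X)$-normalized coordinate on the target.

Let $J\subseteq X$ have $2d+2$ elements, and use a $J$-normalized coordinate on the source. By \eqref{eq:interp}, $h(w)\ll_d\Delta(J)+\epsilon\Delta+\iota$. By \eqref{eq:ht} and \eqref{eq:cr}, the same bound holds for $\Delta$. So $\Delta(J)\gg_d\Delta$, and Lemma~\ref{lem:typical} gives $\beta_4\gg_d\Delta$.

In these coordinates $h(w)\ll_d\Delta$. For $2d+2\le m\le1/\epsilon$, we may therefore apply Lemma~\ref{lem:det} with $s=1$, $g_1=w$, $d_2=\lfloor(m-2)/d\rfloor$ and $M\ll_d\Delta$. It gives $\beta_m\ll_d\Delta/m$, and for smaller $m$ this bound is trivial. The implied constants do not depend on $\epsilon$, so for small $\epsilon$ we contradict Corollary~\ref{cor:growth}.
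\end{proof}

\section{Maps of bounded complexity}\label{sec:large}

In this section we prove the following estimate. Its constants do not depend on the degree of the map.

\begin{thm}\label{thm:large}
Let $K$ be admissible, let $f\in K(x)$ be nonconstant of complexity at most $\sigma$, and let $X\subset\PP^1(K)$ be large in terms of $\sigma$. There is a set $X'\subseteq X$ with $|X\setminus X'|\ll_\sigma1$ such that
\[
h(f)+\deg(f)\big(\Delta(X')+\iota\big)\ll_\sigma\Delta(f(X)).
\]
Here $h(f)$ may be computed in any $X'$-normalized coordinate on the source and any $f(X)$-normalized coordinate on the target.
\end{thm}

The difficulty is that the intermediate functions $u_i$ in Definition~\ref{def:cx} may take values of much larger height than $f$ does. We therefore work with the whole group that they generate, which the heights of values on $X$ make into a normed lattice. We show that the longest vector of a reduced basis occurs with bounded exponents in the defining relations. It can then be eliminated. After boundedly many eliminations, a single function of bounded degree remains, and Proposition~\ref{prop:NC} applies to it.

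\subsection{Heights of the terms of a relation}
Let $\Gamma$ be a subgroup of $K(x)^\times$ containing $K^\times$, such that $\Gamma/K^\times$ is free of finite rank $r$. Assume that every element of $\Gamma$ has complexity at most $\sigma$. Let $X$ be a finite set containing no zero or pole of an element of $\Gamma$. Then
\[
\|u\|_X:=\max_{p,q\in X}h\big(u(p)/u(q)\big)
\]
is a seminorm on $\Gamma/K^\times$. In case (F) its values are integers. In case (N), if $X$ is large, then $\|u\|_X\ge1$ for all nonconstant $u\in\Gamma$, by Lemma~\ref{lem:rojas} and Northcott's theorem.

A \emph{relation of length $m$} is an identity $u_1+\dots+u_m=0$ with all $u_j\in\Gamma$. It is a \emph{circuit} if any $m-1$ of its terms are linearly independent over $K$. Applying Lemma~\ref{lem:rojas} to linear combinations of the terms, we see that a circuit has the following property:
\begin{equation}\label{eq:rank}
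\text{the vectors $(u_1(q),\dots,u_m(q))$, $q\in J$, have rank $m-1$ for every large $J\subseteq X$.}
\end{equation}
Here ``large'' depends only on $m$ and $\sigma$.

In the next lemma we remove the coefficients from a relation by taking a determinant of several solutions. This device is familiar from the theory of unit equations; see \cite{EGST}.

\begin{lem}\label{lem:circuit}
Let $u_1+\dots+u_m=0$ be a circuit, and let $X$ be large in terms of $m$ and $\sigma$. Suppose that no proper nonempty subsum vanishes at a point of $X$, and that $\Gamma/K^\times$ has a basis $e_1,\dots,e_r$ with all $\|e_i\|_X\le\mu$. Then $\|u_i/u_j\|_X\ll_{m,r}\mu+1$ for all $i$ and $j$.
\end{lem}

\begin{proof}
Let $M=\max\|u_i/u_j\|_X$, and assume $M>0$. After renumbering and dividing by a term, we may assume that $u_1=1$ and that $h(u_2(p')/u_2(p''))=M$ for some $p',p''\in X$. Let $S$ be the set of places where $|u_2(p')/u_2(p'')|_v>1$, and put
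\[
\varphi(\alpha)=\sum_{v\in S}\log|\alpha|_v .
\]
This is a homomorphism $K^\times\to\R$ with $|\varphi(\alpha)|\le h(\alpha)$.

The vectors $(\varphi(u_j(q)))_j$, $q\in X$, lie in a cube of side $M$. By the pigeonhole principle, a large subset of $X$ maps into a cube of side $M/8m^2$. By \eqref{eq:rank}, this subset contains points $q_1,\dots,q_{m-1}$ whose vectors $(u_j(q_i))_j$ are linearly independent. Choose $p\in\{p',p''\}$ so that the numbers $t_j=\varphi(u_j(p)/u_j(q_1))$ satisfy $|t_2|\ge M/2$. Since $t_1=0$, we can divide the indices into two nonempty classes so that $|t_i-t_j|\ge M/2m$ whenever $i$ and $j$ lie in different classes.

Consider the matrix with entries $u_j(q)/u_j(q_1)$, whose rows are indexed by $q=p,q_1,\dots,q_{m-1}$. It annihilates $(u_j(q_1))_j$, so the $m!$ signed terms of its determinant have sum zero. The cofactors of its first row are $c\,u_j(q_1)$ for some $c\ne0$. Thus the terms that use the $j$th entry of the first row add up to $c\,u_j(p)$. On each of these terms, $\varphi$ takes a value within $M/8m$ of $t_j$.

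Partition the $m!$ terms into minimal vanishing subsums. The terms belonging to one class of indices have nonzero sum, by hypothesis. So some minimal subsum contains terms $\alpha,\alpha'$ from different classes, and then
\[
h(\alpha/\alpha')\ge|\varphi(\alpha/\alpha')|\ge M/4m.
\]
All the terms lie in the group generated by $-1$ and the at most $mr$ numbers $e_i(q)/e_i(q_1)$, which have height at most $\mu$. Proposition~\ref{prop:nterm} now gives $M\ll\mu+1$.
\end{proof}

\subsection{Eliminating a generator}
We need a way to say that $\Gamma$ has enough short relations, in a form that survives elimination. We use an analogue of the exponential derivations of \cite{Ki}.

The homomorphisms $\theta$ from $\Gamma/K^\times$ to the additive group of $K(x)$ form a $K(x)$-vector space of dimension $r$. Say that $\theta$ \emph{respects} the relation $\sum u_j=0$ if $\sum\theta(u_j)u_j=0$. This condition does not change when the relation is multiplied by an element of $\Gamma$. The logarithmic derivative $\theta_0(u)=u'/u$ respects every relation.

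\begin{defin}
A group $\Gamma$ of rank $r\ge1$ is \textbf{$m$-rigid} if every $\theta$ that respects all relations of length at most $m$ is a multiple of $\theta_0$.
\end{defin}

The linear dependencies among given functions are spanned by those of minimal support. So an $m$-rigid group has $r-1$ circuits of length at most $m$ that are simultaneously respected only by the multiples of $\theta_0$. We call these \emph{defining circuits}.

\begin{lem}\label{lem:elim}
Let $r\ge2$, and let $\Gamma=\Gamma'\cdot e^{\Z}$, where $\Gamma'\supset K^\times$ has rank $r-1$. Suppose that $\Gamma$ has defining circuits of length at most $m$ of the form
\[
F_i(e)=\sum_j\gamma_{ij}e^{a_{ij}}=0,\qquad\gamma_{ij}\in\Gamma',\quad0\le a_{ij}\le m,\quad\min_ja_{ij}=0 .
\]
Then some polynomial $F_i$ has positive degree, and $\Gamma'$ is $m'$-rigid for some $m'=m'(m,r)$.
\end{lem}

\begin{proof}
If all $a_{ij}$ were zero, the homomorphism with $\theta(\Gamma')=0$ and $\theta(e)=1$ would respect the circuits. It is not a multiple of $\theta_0$, so some $a_{ij}$ is positive. The coefficient of that power in $F_i$ comes from a proper subsum of a circuit, so it is nonzero.

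Call a sum of boundedly many elements of $\Gamma'$ a \emph{short sum}. Let $G$ be the squarefree part of the greatest common divisor of the $F_i$ over $K(\Gamma')$. Then $G(e)=0$ and $G'(e)\ne0$. Euclid's algorithm finds $G$ and the quotients $F_i/G$ in boundedly many field operations. After clearing denominators, we have
\[
c\,F_i=Q_iG,
\]
where $c\ne0$, and where $c$ and all coefficients of $G$ and the $Q_i$ are short sums.

Suppose that $\theta$ is defined on $\Gamma'$ and respects its relations of length at most $m'$. If $m'$ is large enough, the rule $\partial(\sum\gamma_j)=\sum\theta(\gamma_j)\gamma_j$ is well defined on the short sums occurring in these identities. It is additive and obeys the Leibniz rule on them. For a polynomial $F$ with such coefficients, let $F^\partial$ be obtained by applying $\partial$ to the coefficients. Extend $\theta$ to $\Gamma$ by choosing $\theta(e)$ so that the expression
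\[
\mathcal DF:=F^\partial(e)+eF'(e)\,\theta(e)
\]
vanishes for $F=G$. The Leibniz rule and $F_i(e)=G(e)=0$ give $c\,\mathcal DF_i=Q_i(e)\,\mathcal DG=0$. Thus $\theta$ respects the defining circuits of $\Gamma$, and so it is a multiple of $\theta_0$.
\end{proof}

\subsection{Heights of functions}
We use a height on $K(x)$ that records both the coefficients and the degree. Fix a coordinate and a number $T\ge0$. For $u\in K(x)$, let $\nu_v(u)$ be $\log^+$ of the Gauss norm of $u$ if $v$ is nonarchimedean, and the mean of $\log^+|u|_v$ on the unit circle otherwise. Put
\[
H(u):=\sum_v\nu_v(u)+\sum_z\big(h(z)+T\big),
\]
where $z$ runs over the poles of $u$ in $\PP^1(\overline K)$, with multiplicity.

This is an integral of $\log^+|u|$ over a family of absolute values. Hence $H(uw)\le H(u)+H(w)$ and $H(u+w)\le H(u)+H(w)+\iota\log2$. If $u=P/Q$ in lowest terms, Jensen's formula and the product formula express $H(u)-T\deg u$ as the sum over $v$ of the corresponding means of $\log\max\{|P|_v,|Q|_v\}$. It follows that $H(u^a)=|a|H(u)$ for $a\in\Z$, and that
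\begin{equation}\label{eq:Hh}
|H(u)-h(u)-T\deg u|\le\iota\deg u .
\end{equation}
The usual local bound for the roots of a polynomial gives one more property. If $c_0,\dots,c_a\in K(x)$ are not all zero, then
\begin{equation}\label{eq:root}
\sum_{j=0}^ac_ju^j=0\quad\Longrightarrow\quad H(u)\ll_a\sum_jH(c_j)+\iota .
\end{equation}

\begin{prop}\label{prop:rigid}
Let $\Gamma$ be an $m$-rigid group of rank $r$ with $[K(x):K(\Gamma)]\le m$, whose elements have complexity at most $\sigma$. Let $X$ be a large set containing no zero or pole of an element of $\Gamma$. There is a set $X'\subseteq X$ with $|X\setminus X'|\ll1$ such that, in every $X'$-normalized coordinate and with $T=\Delta(X')$,
\[
H\big(u/u(q)\big)\ll\|u\|_X\qquad(u\in\Gamma,\ q\in X').
\]
All constants depend only on $m$, $r$ and $\sigma$.
\end{prop}

\begin{proof}
We use induction on $r$. Suppose first that $r=1$. Take $X'=X$, and let $w$ generate $\Gamma/K^\times$, with $w(q)=1$. Then $\deg w\le m$, and $h(w(p))\le\|w\|_X$ for $p\in X$. Also $\iota\le\|w\|_X$. Proposition~\ref{prop:NC} and \eqref{eq:cr} give $\Delta(X)\ll\|w\|_X$. Then \eqref{eq:interp} and \eqref{eq:Hh} give $H(w)\ll\|w\|_X$, and the claim follows by taking powers.

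Now let $r\ge2$. Choose defining circuits, and remove from $X$ the zeros of their proper nonempty subsums. By Lemma~\ref{lem:rojas} this removes boundedly many points. Call the remaining set $X_1$, and write $\|\cdot\|=\|\cdot\|_{X_1}$.

The elements of seminorm zero form a saturated sublattice of $\Gamma/K^\times$. All other elements have seminorm at least $1$, so the seminorm extends to a norm on the real span of the quotient lattice. By reduction theory, $\Gamma/K^\times$ has a basis $e_1,\dots,e_r$ such that
\begin{equation}\label{eq:reduced}
\sum_i|a_i|\,\|e_i\|\ll\Big\|\prod_ie_i^{a_i}\Big\|\qquad(a_i\in\Z).
\end{equation}
We may assume that $e=e_r$ has the largest seminorm, and we call this seminorm $\mu$.

\smallskip\noindent\textbf{Case 1: $\mu>0$.} Then $\mu\ge1$. Let $\Gamma'$ be generated by $K^\times$ and $e_1,\dots,e_{r-1}$. Divide each defining circuit by a term in which the exponent of $e$ is least. By Lemma~\ref{lem:circuit}, every term $\gamma e^a$, with $\gamma\in\Gamma'$, now has seminorm $\ll\mu$. By \eqref{eq:reduced},
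\[
0\le a\ll1\qquad\text{and}\qquad\|\gamma\|\ll\mu .
\]
Lemma~\ref{lem:elim} shows that $\Gamma'$ is $m'$-rigid and that $[K(x):K(\Gamma')]\le m'$, for some $m'\ll1$. Apply the induction hypothesis to $\Gamma'$ and $X_1$, and let $X'$ be the resulting set. Fix $q\in X'$, and write $\tilde u=u/u(q)$.

Take a defining circuit $\sum u_j=0$, with $u_j=\gamma_je^{a_j}$, that has positive degree in $e$. It can be written as
\[
\sum_ju_j(q)\,\tilde\gamma_j\,\tilde e^{\,a_j}=0 .
\]
By \eqref{eq:rank}, the vector $(u_j(q))_j$ spans the kernel of a matrix $(\tilde u_j(q_i))$ of bounded size, with $q_i\in X_1$. The entries of this matrix have height $\ll\mu$, and one of the $u_j$ equals $1$. So $h(u_j(q))\ll\mu$ by Cramer's rule. By induction, $H(\tilde\gamma_j)\ll\mu$. Hence $H(\tilde e)\ll\mu$ by \eqref{eq:root}. For an arbitrary $u=\gamma e^a\in\Gamma$, we conclude from \eqref{eq:reduced} that
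\[
H(\tilde u)\ll\|\gamma\|+|a|\mu\ll\|u\|\le\|u\|_X .
\]

\smallskip\noindent\textbf{Case 2: $\mu=0$.} This occurs only in case (F). Scale the $e_i$ so that all their values on $X_1$ lie in $k$. View the defining circuits as Laurent polynomials in $e_1,\dots,e_r$. By \eqref{eq:rank} and Cramer's rule, they have coefficients in $k$ after scaling. So they define a variety $V$ over $k$.

Let $L=K\overline k$, and let $C\subseteq V_L$ be the curve parametrized by $(e_1,\dots,e_r)$. The condition on defining circuits says that their Jacobian matrix has rank $r-1$ at the generic point of $C$. Hence $C$ is an irreducible component of $V_L$, and so it is defined over $\overline k$. It is a rational curve. There is therefore a $w\in L(x)$ with $L(w)=L(\Gamma)$ and $e_1,\dots,e_r\in\overline k(w)$.

We have $\deg w\le m$ and $w(X_1)\subset\PP^1(\overline k)$. Proposition~\ref{prop:NC}, applied over $L$, gives $\Delta(X_1)=0$. In an $X_1$-normalized coordinate, \eqref{eq:interp} then gives $h(w)=0$. So $w$ and all the $e_i$ have constant coefficients. With $X'=X_1$, we get $H(u/u(q))=0$ for all $u\in\Gamma$.
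\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Choose an $f(X)$-normalized coordinate on the target. This raises the complexity of $f$ by at most $2$. Let $\Gamma$ be the last group in the chain of Definition~\ref{def:cx}. Its rank and the complexities of its elements are bounded, and $K(\Gamma)=K(x)$. It is also $3$-rigid. Indeed, suppose that $\theta$ respects the relations of length $3$. After subtracting a multiple of $\theta_0$ we have $\theta(x)=0$, and then $\theta(u_i)=0$ for all $i$ by induction.

Remove from $X$ the boundedly many zeros and poles of the $u_i$, and apply Proposition~\ref{prop:rigid}. The values of $f$ on $X$ have height at most $\Delta(f(X))$, so
\[
H(f)\le H\big(f/f(q)\big)+h(f(q))\ll\Delta(f(X)).
\]
Since $X'$ is large, $T=\Delta(X')\ge2\iota$, and the theorem follows from \eqref{eq:Hh}. Passing to another $f(X)$-normalized coordinate changes $h(f)$ by $O(\Delta(f(X))+\iota)$.
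\end{proof}

\section{Expansion and uniform boundedness}\label{sec:dyn}

\subsection{Proof of Theorem~\ref{thm:expand}}
Suppose that $\Delta=\Delta(X_0)>0$ and that $\Delta(X_i)\le A\Delta$ for all $i\le s$. We will find a subset of some $X_i$ that violates Corollary~\ref{cor:growth}. Implied constants depend on $\sigma$ and $A$, \emph{but not on $s$}. We choose $B$ after $s$, so by Lemma~\ref{lem:rojas} all the $X_i$ may be assumed large in terms of $s$.

\smallskip\noindent\textbf{Step 1: a lower bound for every subset.}
Fix $a$ with $2^a\ge8A$, and take $s>a$. The map $g=f_a\circ\dots\circ f_1$ has complexity at most $a\sigma$ and degree $d\ge8A$. Fix $m_0\ge4$ such that Theorem~\ref{thm:large} applies to maps of this complexity and sets of $m_0$ points.

Let $I\subseteq X_a$ have $m_0$ elements, and write $I=g(J)$ with $J\subseteq X_0$ and $|J|=m_0$. By Theorem~\ref{thm:large}, there are a $J$-normalized coordinate on the source and an $I$-normalized coordinate on the target in which $h(g)+\iota d\ll\Delta(I)$. For every $p\in X_0$ we have $h(g(p))\le A\Delta$, so \eqref{eq:ht} gives
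\[
h(p)\le\frac{A\Delta}d+2h(g)+2\iota\log2d\le\frac\Delta8+O(\Delta(I)).
\]
By \eqref{eq:cr}, $\Delta\le\Delta/2+O(\Delta(I))$. Thus
\begin{equation}\label{eq:everyI}
\Delta(I)\gg\Delta\qquad\text{for every $m_0$-element set }I\subseteq X_a .
\end{equation}

\smallskip\noindent\textbf{Step 2: coordinates of small height.}
For $a<i\le s$, apply Theorem~\ref{thm:large} to $f_i$ and $X_{i-1}$, obtaining a set $X'_{i-1}$. Let $Y$ be the set of points of $X_a$ whose image in $X_{i-1}$ lies in $X'_{i-1}$ for each such $i$. By Lemma~\ref{lem:rojas}, $Y$ and its images $Y_i\subseteq X_i$ are large. Choose a $Y_i$-normalized coordinate on the $i$th copy of $\PP^1$, for $a\le i\le s$. Then Theorem~\ref{thm:large} gives
\begin{equation}\label{eq:small}
h(f_i)\ll\Delta,\qquad\deg(f_i)\,h(p)\ll\Delta\qquad(a<i\le s,\ p\in Y_{i-1}).
\end{equation}
By \eqref{eq:everyI} and Lemma~\ref{lem:typical},
\begin{equation}\label{eq:beta4}
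\Delta\ll\beta_4(Y)\le\Delta(Y)\le A\Delta .
\end{equation}

\smallskip\noindent\textbf{Step 3: too few close pairs.}
Let $6\le m\le2^{s-a}$. Let $j\ge0$ be the largest integer for which $e:=\deg f_{a+1}\cdots\deg f_{a+j}$ is at most $m-2$. Then $j\le\log_2m$ and $j<s-a$. Put $t=\lfloor(m-2)/e\rfloor$, so that
\[
t<\deg f_{a+j+1}\qquad\text{and}\qquad m/3\le et\le m-2 .
\]
By \eqref{eq:small}, Lemma~\ref{lem:det} applies to $Y$ and $f_{a+1},\dots,f_{a+j}$, with final integer $t$ and with $M\ll\Delta$. Since $Y$ is large in terms of $s$, it gives
\[
\beta_m(Y)\ll\Delta\,\frac{\log m}m .
\]
This bound is trivial for $m=4,5$. The constants here and in \eqref{eq:beta4} are independent of $s$, so for large $s$ we contradict Corollary~\ref{cor:growth}. \qed

\subsection{Proofs of the dynamical theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lang}]
Suppose that $J$ is a set of $B$ points with $\hat h_f\le d^{-B}h_*(f)$, and put $X=J\cup f(J)$. Apply Theorem~\ref{thm:large} to $f$ and $J$. The two coordinates that it uses are both $X$-normalized, so they differ by a M\"obius map of height $\ll\Delta(X)$. Hence some conjugate of $f$ has height $\ll_\sigma\Delta(X)$. In case (F) this height is at least $1$, because $f$ is not isotrivial. So in both cases
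\[
h_*(f)+\iota d\ll_\sigma\Delta(X),
\]
and in particular $\Delta(X)>0$.

Now choose a coordinate in which $h(f)\le2h_*(f)$. By \eqref{eq:ht} and the usual telescoping sum, $|\hat h_f-h|\ll h_*(f)+\iota\log2d$. For $i<B$, the points of $f^i(X)$ have canonical height at most $h_*(f)$. So \eqref{eq:cr} gives
\[
\Delta(f^i(X))\le C\Delta(X)\qquad(i<B),
\]
where $C$ depends only on $K$ and $\sigma$. Apply Theorem~\ref{thm:expand} with $A=C+1$. If our $B$ exceeds both of the integers that it provides, we have a contradiction. This proves part (1) of Theorem~\ref{thm:lang}, which contains Theorem~\ref{thm:main}.

If $p$ is not preperiodic, then by (1) one of the distinct points $p,f(p),\dots,f^B(p)$ has canonical height greater than $d^{-B}h_*(f)$. Part (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semigroup}]
We absorb the factors of degree one into their neighbors, replacing $\sigma$ by $\sigma+4$. So we may assume that every $f_i$ has degree at least two. Extend the sequence $f_i$ periodically.

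Let $X_0$ be a finite union of $K$-rational cycles of $f$, and put $X_i=f_i(X_{i-1})$. The sequence $X_i$ is periodic, and its members all have the same cardinality. Suppose that this cardinality is large. Apply Theorem~\ref{thm:expand} with $A=2$, starting from an index at which $\Delta(X_i)$ is greatest. We find that $\Delta(X_i)=0$ for all $i$.

In case (N) this contradicts Northcott's theorem. In case (F), any two $X_i$-normalized coordinates differ by an element of $\mathrm{PGL}_2(k)$. Theorem~\ref{thm:large} shows that $h(f_i)=0$ in such coordinates, that is, $f_i\in k(x)$. Using the same coordinate for $X_\ell=X_0$, we see that $f$ is isotrivial, which is again a contradiction.
\end{proof}

\begin{remark}\label{rem:proofanyk}
The arguments of this section use the finite generation of $k$ only through Lemma~\ref{lem:rojas} and Theorem~\ref{thm:large}. For maps of bounded degree, the first is trivial. The second holds with $X'=X$, by Proposition~\ref{prop:NC} and \eqref{eq:interp}. Since the constants of Section~\ref{sec:config} depend on $K$ only through $g_K$, this proves the assertion of Remark~\ref{rem:anyk}.
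\end{remark}

\end{document}
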